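\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\out}{\mathrm{Out}}
\newcommand{\sout}{\mathrm{SOut}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Mc}{\mathrm{Mc}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
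\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\bA}{\mathbf A}
\newcommand{\CV}{\mathcal{CV}}

\title[The Tits building and the dualizing module of $\out(F_N)$]{Jacobi diagrams, the Tits building, and the dualizing module of $\out(F_N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue for $\out(F_N)$ of the Borel--Serre theorem that the dualizing module of $\SL_N(\Z)$ is the Steinberg module. The dualizing module of $\out(F_N)$ is the top homology of the same Tits building, with coefficients in groups of marked trivalent graphs modulo the IHX relation. It is generated by apartments, and all lower homology vanishes. We obtain a similar description on the boundary of Outer space, answer a question of Wade and Wasserman, and show that stabilizers of free factor systems and of finite sets of conjugacy classes are virtual duality groups.
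\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dualizing modules and buildings}

Let $G$ be a virtually torsion-free group acting properly and cocompactly on a contractible complex $X$. By Bieri and Eckmann \cite{BE}, $G$ is a \emph{virtual duality group} of dimension $n$ exactly when $H^*_c(X;\Z)$ is torsion-free and vanishes outside degree $n$. The \emph{dualizing module} $D=H^n_c(X;\Z)$ then gives isomorphisms
\[ H^k(G';M)\cong H_{n-k}(G';M\otimes D)\]
for torsion-free subgroups $G'$ of finite index.

For $\SL_N(\Z)$, Borel and Serre \cite{BS} showed that $D$ is the Steinberg module $\St_N$, the top reduced homology of the rational Tits building. For mapping class groups, Harer \cite{Harer} showed that it is the reduced homology of the curve complex. Both proofs apply Lefschetz duality to a contractible manifold with corners.

Bestvina and Feighn \cite{BF} proved that $\out(F_N)$ is a virtual duality group of dimension $2N-3$, and Bux, Smillie and Vogtmann \cite{BSV} gave a simpler proof. Neither proof relates $D$ to a building. Hatcher and Vogtmann \cite{HVff} asked whether the free factor complex plays this role for $\mathrm{Aut}(F_N)$, and Himes, Miller, Nariman and Putman \cite{HMNP} showed that it does not when $N=5$. Wade and Wasserman \cite{WW} examined how Harer's argument breaks down on Outer space, which is not a manifold. They described $D$ using the local cohomology of the spine, and left open how $D$ is related to the boundary of Outer space.

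We show that the theorems of Borel--Serre and Harer both hold for $\out(F_N)$ once the orientation module $\Z$ is replaced by groups of Jacobi diagrams. Throughout, $N\geq 2$.

\subsection{Marked Jacobi diagrams}\label{s:jacobi}

An edge $e$ of a marked graph $\Gamma$ determines, up to sign, a class $\lambda_e\in H^1(F_N;\Q)$ that counts signed crossings of $e$. The graph is \emph{reduced} if it has no separating edges. A subspace of $H^1(F_N;\Q)$ is \emph{visible} in $\Gamma$ if it is spanned by some of the $\lambda_e$.

Let $\cT_N$ be the Tits building of $H^1(F_N;\Q)$. Its simplices are the flags of proper nonzero subspaces, and it has dimension $N-2$. We regard the empty flag as a simplex of dimension $-1$. A flag is visible in $\Gamma$ if all of its terms are.

For a flag $\sigma$, let $J_\sigma$ be the following abelian group. It has a generator $[\Gamma]_\sigma$ for each reduced trivalent marked graph $\Gamma$ in which $\sigma$ is visible, together with an ordering of the edges of $\Gamma$. There are two kinds of relation.
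\begin{itemize}
\item Reordering the edges multiplies a generator by the sign of the permutation.
\item (IHX) Suppose that $\sigma$ is visible in a reduced marked graph with ordered edges that is trivalent except for one vertex of valence four. Let $\Gamma_I,\Gamma_H,\Gamma_X$ be its three blow-ups, each with the new edge listed first. Then
\[[\Gamma_I]_\sigma+[\Gamma_H]_\sigma+[\Gamma_X]_\sigma=0,\]
where any term with a separating edge is omitted.
\end{itemize}
Without markings and flags, such diagrams are familiar from finite type invariants \cite{BN}. If $\tau$ is a face of $\sigma$, there is a map $J_\sigma\to J_\tau$ sending $[\Gamma]_\sigma$ to $[\Gamma]_\tau$. The alternating sums of these maps define an augmented chain complex of $\out(F_N)$-modules, whose homology we denote by $\widetilde H_*(\cT_N;J)$.

Let $\Gamma$ be reduced and trivalent, and let $e_1,\dots,e_N$ be the edges outside a maximal tree. For a permutation $\pi$, let $\sigma_\pi$ be the complete flag whose $i$th term is spanned by $\lambda_{e_{\pi(1)}},\dots,\lambda_{e_{\pi(i)}}$. The associated \emph{apartment} is the cycle
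\[ [\Gamma;e_1,\dots,e_N]=\sum_{\pi\in S_N}\mathrm{sgn}(\pi)\,[\Gamma]_{\sigma_\pi}.\]

\begin{thmA}\label{t:main}
The dualizing module of $\out(F_N)$ is $D\cong\widetilde H_{N-2}(\cT_N;J)$. More precisely, there is an exact sequence of $\out(F_N)$-modules
\[0\to D\to\bigoplus_{\dim\sigma=N-2}J_\sigma\to\cdots\to\bigoplus_{\dim\sigma=0}J_\sigma\to J_\emptyset\to0,\]
and the image of $D$ is generated, as an abelian group, by the apartments.
\end{thmA}

Replacing each $J_\sigma$ by $\Z$ gives the Solomon--Tits sequence for $\St_N$. When $N=2$ each $J_\sigma$ is infinite cyclic, and the theorem says that the dualizing module of $\mathrm{GL}_2(\Z)$ is $\St_2\otimes\det$. For larger $N$ the coefficients are part of the answer, and we do not claim a description with constant coefficients.

\subsection{A substitute for Lefschetz duality}

Borel and Serre use the manifold structure to know that each open face of their bordification has compactly supported cohomology only in its top degree. This property survives in Outer space. Let $\CV^r_\sigma$ be the open subset of reduced Outer space on which $\sigma$ is visible.

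\begin{thmA}\label{t:open}
For every flag $\sigma$, we have $H^k_c(\CV^r_\sigma;\Z)=0$ for $k\neq 3N-4$, and $H^{3N-4}_c(\CV^r_\sigma;\Z)\cong J_\sigma$ is free abelian.
\end{thmA}

From this we deduce that the reduced spine $X^r_N$ satisfies
\[H^k_c(X^r_N;\Z)\cong\widetilde H_{3N-5-k}(\cT_N;J).\]
For reasons of dimension, the left side vanishes when $k>2N-3$ and the right side vanishes when $k<2N-3$. This proves exactness in Theorem~\ref{t:main}. It also recovers the Bestvina--Feighn theorem, which we do not assume.

Let $\sout(F_N)$ be the preimage of $\SL_N(\Z)$, and let $A_N$ be the group of $\sout(F_N)$-coinvariants of $J_\emptyset$. This is a finitely generated group of unmarked diagrams.

\begin{corA}\label{c:free}\leavevmode
\begin{enumerate}[(i)]
\item The module $D$ is free abelian, and the local homology sheaf of $X_N^r$ is semistable.
\item The group $A_N$ has positive rank, and there is a surjection $D\to\St_N\otimes A_N$ of $\sout(F_N)$-modules. If $\Lambda\leq\SL_N(\Z)$ has finite index and preimage $\widetilde\Lambda$, then $H^{2N-3}(\widetilde\Lambda;\Q)$ surjects onto $H^{\binom N2}(\Lambda;\Q)\otimes A_N$.
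\end{enumerate}
\end{corA}

Part (i) answers Question~3 of \cite{WW}. As suggested there, it can also be extracted from the Morse theory of \cite{BSV}.

\subsection{The boundary of Outer space}

Let $\cF_N$ be the complex of proper nontrivial free factor systems. Br\"uck and Gupta \cite{BG} showed that it is homotopy equivalent to the simplicial boundary of Outer space. A free factor system is \emph{visible} in a marked graph if it is given by the components of a subgraph. For a simplex $\bA$ of $\cF_N$, define $\widehat J_\bA$ as in Section~\ref{s:jacobi}, but now allowing separating edges. The following is the analogue of Harer's theorem.

\begin{thmA}\label{t:boundary}
There is an isomorphism $D\cong\widetilde H_{N-2}(\cF_N;\widehat J)$ of $\out(F_N)$-modules, and $\widetilde H_j(\cF_N;\widehat J)=0$ for $j\neq N-2$.
\end{thmA}

Theorem~D of \cite{WW} expresses the integral homology of the boundary as twisted cohomology of the spine. Our theorem goes the other way, and recovers the integral cohomology of the spine from the boundary.

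\subsection{New duality groups}

The same method applies to subgroups.

\begin{thmA}\label{t:groups}
The following subgroups of $\out(F_N)$ are virtual duality groups.
\begin{enumerate}[(i)]
\item The stabilizer of any chain of proper free factor systems. For a single system with $k$ factors, the dimension is $2N-2-k$.
\item The stabilizer of any finite set of conjugacy classes of $F_N$.
\end{enumerate}
\end{thmA}

The groups in (ii) are the \emph{McCool groups}. They include $\out(F_N)$ itself, mapping class groups of punctured surfaces, and the pure symmetric outer automorphism groups (compare \cite{BMMM}). We deduce (ii) from (i) and the surface case.

\subsection{Further questions}

\begin{question}
Are the maps $J_\sigma\to J_\emptyset$ injective? If so, then $D$ is the span of the apartments in $\St_N\otimes J_\emptyset$.
\end{question}

\begin{question}
Theorem~\ref{t:main} gives a spectral sequence converging to $H^*(\out(F_N);\Q)$, built from one graph complex for each of the $2^{N-1}$ orbits of flags (see Remark~\ref{r:graph}). Which classes survive?
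\end{question}

\subsection{The structure of this article}

Section~\ref{s:graphs} reduces the vanishing theorems to statements about finite complexes of splits, which are proved in Section~\ref{s:splits}. Section~\ref{s:dualizing} proves Theorems~\ref{t:main} and~\ref{t:open} and Corollary~\ref{c:free}. Section~\ref{s:ffs} proves Theorems~\ref{t:boundary} and~\ref{t:groups}.

\section{Marked graphs and the Whitehead norm}\label{s:graphs}

\subsection{Marked graphs as sets of splittings}

A \emph{marked graph} is a finite connected graph with all valences at least three, whose fundamental group is identified with $F_N$ up to conjugation. We recall some standard facts from \cite{CV} and \cite[Appendix]{Hatcher}.

Each edge determines a one-edge free splitting of $F_N$. Distinct edges give distinct splittings, and these splittings determine the marked graph. We therefore regard a marked graph $\Gamma$ as a set of splittings, which we still call edges. A subset $S\subseteq\Gamma$ is a marked graph if and only if $\Gamma-S$ is a forest, and it is then obtained by collapsing that forest. Equivalently, the classes $\lambda_e$ with $e\in S$ span $H^1(F_N;\Q)$. An edge $e$ separates if and only if $\lambda_e=0$.

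Let $\cG$ be the poset of marked graphs under inclusion, and $\cR$ the subposet of reduced ones. Their realizations $X_N$ and $X^r_N$ are the \emph{spine} and the \emph{reduced spine}. Both are contractible of dimension $2N-3$, and $\out(F_N)$ acts on them properly and cocompactly.

A \emph{split} of a finite set is a partition into two parts, each with at least two elements. Two splits are \emph{compatible} if a part of one is disjoint from a part of the other. Let $E_v$ be the set of half-edges at a vertex $v$ of a marked graph $\rho$. A marked graph containing $\rho$ is the same thing as a choice, for each $v$, of a set of pairwise compatible splits of $E_v$. We identify a split with the edge that it inserts. Note that
\begin{equation}\label{e:count}
\sum_v(|E_v|-3)=3N-3-|\rho|.
\end{equation}

\subsection{Two cochain complexes}

A \emph{family} is an upward-closed subset $\cO$ of $\cG$ or of $\cR$. For a finite set $S$, put $\ori(S)=\bigwedge^{|S|}\Z^S$. The \emph{graph complex} of $\cO$ is
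\[C^k(\cO)=\bigoplus_{\Gamma\in\cO,\ |\Gamma|=k}\ori(\Gamma),\qquad \delta\gamma=\sum_{\alpha}\alpha\wedge\gamma\quad\text{for }\gamma\in\ori(\Gamma),\]
where $\alpha$ runs over the splits with $\Gamma+\alpha\in\cO$. A graph with $k$ edges gives an open $(k-1)$-simplex in Outer space. Hence $H^k(C^*(\cO))$ is $H_c^{k-1}$ of the union of the open simplices given by $\cO$. The top group $H^{3N-3}(C^*(\cO))$ is presented by trivalent graphs and IHX relations.

The realization $|\cO|$ is a locally finite cube complex \cite{HVrat,ConantV}. It has a cube
\[[S,\Gamma]=\{x\in[0,1]^\Gamma: x_e=1\text{ for all }e\in S\}\]
for each pair $S\subseteq\Gamma$ in $\cO$. Thus $C^*_c(|\cO|)$ is the direct sum of the groups $\ori(\Gamma-S)$, with coboundary
\begin{equation}\label{e:cube}
d\,\omega_{[S,\Gamma]}=\sum_{e\in S,\ S-e\in\cO}(e\wedge\omega)_{[S-e,\Gamma]}\ -\sum_{\alpha}(\alpha\wedge\omega)_{[S,\Gamma+\alpha]}.
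\end{equation}

We call a cochain complex \emph{$m$-concentrated} if its cohomology is free abelian and vanishes outside degree $m$. Suppose that a complex is the union of subcomplexes $0=C_0\subseteq C_1\subseteq\cdots$ with $m$-concentrated quotients $C_{i+1}/C_i$. Then it is $m$-concentrated, by the long exact sequences and passage to the direct limit.

A finite simplicial complex is \emph{$m$-concentrated} if its augmented cochain complex is, where a simplex is graded by its \emph{number of vertices}. So $S^{m-1}$ is $m$-concentrated, the empty complex is $0$-concentrated, and an acyclic complex is $m$-concentrated for every $m$. These degrees add under joins.

\subsection{The norm}

We use a real-valued version of the norm of \cite{CV,BSV}, which goes back to Whitehead. A function $c$ on the subsets of $E$ is \emph{symmetric} if $c(A)=c(E-A)$. It is \emph{submodular} if
\[c(A)+c(B)\geq c(A\cap B)+c(A\cup B).\]

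\begin{lemma}\label{l:norm}
There is an injective function $c$ from one-edge free splittings to positive real numbers with the following properties.
\begin{enumerate}[(i)]
\item For each $t$, only finitely many marked graphs have $\|\Gamma\|:=\sum_{e\in\Gamma}c(e)\leq t$.
\item At each vertex $v$ of a marked graph, there is a nonnegative symmetric submodular function on the subsets of $E_v$, also denoted by $c$. It takes the value $c(e)$ on each half-edge of an edge $e$, and the value $c(\alpha)$ on each part of a split $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a basis $x_1,\dots,x_N$, and list the nontrivial conjugacy classes as $w_1,w_2,\dots$. Let $|e|_w$ be the translation length of $w$ in the splitting $e$. In any marked graph containing $e$, this is the number of times that the immersed loop representing $w$ crosses $e$. It is at most $C_e|w|$ for some constant $C_e$. Put
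\[c(e)=\sum_i\varepsilon_i|e|_{w_i},\qquad 0<\varepsilon_i<2^{-i}/|w_i|.\]
There are countably many splittings, and they have distinct length functions \cite{CM}. So $c$ is almost surely injective if the $\varepsilon_i$ are chosen independently and uniformly.

A bound on the norm of a rose bounds the lengths of the $x_i$ and $x_ix_j^{\pm1}$ in it. This leaves finitely many roses \cite[Section~4]{BSV}. Every marked graph contains a rose, and every rose has finitely many blow-ups, so (i) follows.

Each passage of an immersed loop through $v$ uses a pair of distinct half-edges. For $A\subseteq E_v$, let $c(A)$ count the passages that use exactly one element of $A$, giving weight $\varepsilon_i$ to those of $w_i$. This is the cut function of a graph on $E_v$ with nonnegative weights, so it is symmetric and submodular. It has the stated values because an immersed loop lifts to an immersed loop in a blow-up.
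\end{proof}

\subsection{Matroidal families}

\begin{definition}
A family $\cO$ is \emph{matroidal of rank $r$} if, for each $\Gamma\in\cO$, the minimal elements of $\cO$ contained in $\Gamma$ are the bases of a rank $r$ matroid on $\Gamma$.
\end{definition}

Let $\rho$ be minimal in such a family. For a split $\alpha$ with $\rho+\alpha\in\cO$, put
\[\Ex(\alpha)=\{e\in\rho:\rho+\alpha-e\in\cO\}.\]
We define two complexes whose simplices are compatible sets of these splits. The vertices of $K^\forall_\rho$ are the $\alpha$ with $c(\alpha)>c(e)$ for all $e\in\Ex(\alpha)$. The vertices of $K^\exists_\rho$ are the $\alpha$ with $c(\alpha)>c(e)$ for some $e\in\Ex(\alpha)$.

\begin{proposition}\label{p:morse}
Let $\cO$ be matroidal of rank $r$, and put $m=3N-3-r$.
\begin{enumerate}[(i)]
\item If every $K^\forall_\rho$ is $m$-concentrated, then $C^*(\cO)$ is $(3N-3)$-concentrated.
\item If every $K^\exists_\rho$ is $m$-concentrated, then $C^*_c(|\cO|)$ is $m$-concentrated.
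\end{enumerate}
\end{proposition}

\begin{proof}
In a matroid whose elements have distinct weights, there is a unique basis of least weight. It is the only basis whose weight cannot be lowered by a single exchange. The same holds for greatest weight (see \cite[Section~1.8]{Oxley}). Write $\rho^-(\Gamma)$ and $\rho^+(\Gamma)$ for the bases of least and greatest norm in $\Gamma$. For a minimal $\rho\subseteq\Gamma$, it follows that:
\begin{itemize}
\item $\rho=\rho^-(\Gamma)$ if and only if $\Gamma-\rho$ is a simplex of $K^\forall_\rho$, possibly empty;
\item $\rho=\rho^+(\Gamma)$ if and only if $\Gamma-\rho$ contains no vertex of $K^\exists_\rho$.
\end{itemize}
By Lemma~\ref{l:norm}(i), the values of the norm can be listed as an increasing sequence.

(i) Enlarging $\Gamma$ either fixes $\rho^-(\Gamma)$ or strictly lowers its norm. So the conditions $\|\rho^-(\Gamma)\|\leq t$ filter $C^*(\cO)$ by subcomplexes. Each successive quotient is a direct sum over minimal elements $\rho$. The summand for $\rho$ is the augmented cochain complex of $K^\forall_\rho$, shifted up by $r$.

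(ii) Shrinking $S$ either fixes $\rho^+(S)$ or strictly lowers its norm. By \eqref{e:cube}, the conditions $\|\rho^+(S)\|\leq t$ filter $C_c^*(|\cO|)$ by subcomplexes. In a successive quotient, the summand for $\rho$ is spanned by the cubes $[S,\Gamma]$ with $\rho\subseteq S\subseteq\rho\cup\Gamma^\circ$. Here $\Gamma^\circ$ is the set of elements of $\Gamma-\rho$ that are not vertices of $K^\exists_\rho$.

The cubes with $\Gamma^\circ\neq\emptyset$ span a subcomplex of this summand. When it is filtered by $|\Gamma|$, each $\Gamma$ contributes the augmented chain complex of the simplex on $\Gamma^\circ$. So this subcomplex is acyclic. The quotient is spanned by the cubes $[\rho,\Gamma]$ with $\Gamma^\circ=\emptyset$, and is the augmented cochain complex of $K^\exists_\rho$.
\end{proof}

\section{Complexes of splits}\label{s:splits}

\subsection{Subcomplexes of the Coxeter sphere}

\begin{lemma}\label{l:sphere}
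Let $I$ be a set with $s\geq1$ elements. Let $\phi$ be a submodular function on its subsets, with $\phi(\emptyset)\geq0$ and $\phi(I)\geq0$. Then the order complex $L$ of the proper nonempty subsets $B$ with $\phi(B)\geq0$ is $(s-1)$-concentrated.
\end{lemma}

\begin{proof}
The order complex of all proper nonempty subsets triangulates the sphere $S^{s-2}$ of rays in $\R^I/\R\mathbf 1$, with $B$ placed at its indicator vector. If $\phi\geq0$, then $L$ is this sphere. So assume that $\phi$ takes a negative value.

Lowering $\phi(\emptyset)$ and $\phi(I)$ to zero preserves submodularity, and we do so. Extend $\phi$ linearly over the cone on each simplex. By Lov\'asz \cite[Section~4]{Lovasz}, submodularity is equivalent to convexity of this extension. So $\{\phi<0\}$ is a nonempty convex cone that misses the origin, and its image in the sphere is contractible.

This image deformation retracts onto the full subcomplex $L^-$ on the vertices with $\phi<0$, by shrinking the other barycentric coordinates. Hence $L^-$ is contractible. The complement of $L^-$ deformation retracts onto $L$, so $L$ is acyclic by Alexander duality.
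\end{proof}

\subsection{Lists of tests}

Let $E$ be a finite set with a symmetric submodular function $c$. A \emph{test} is a pair $\{x,y\}$ of distinct elements of $E$, together with a real \emph{threshold} $\theta$. Fix a finite ordered list of tests. A subset $A\subset E$ is \emph{good} if it separates the pair of some test, and $c(A)\geq\theta$ for the first test whose pair it separates. A split is good if its parts are.

\begin{theorem}\label{t:splits}
Suppose that $|E|=n\geq3$ and that every singleton is good. Then the complex $K$ of compatible sets of good splits is $(n-3)$-concentrated.
\end{theorem}

\begin{proof}
We use induction on $n$. If $n=3$, then $K$ is empty. In general, let the first test have pair $\{x,y\}$ and threshold $\theta$, and put $E'=E-\{x,y\}$.

A split that does not separate $x$ from $y$ has a unique part contained in $E'$, which we call its \emph{branch}. Two such splits are compatible if and only if their branches are nested or disjoint. Every other split has a part $\{x\}\cup B$ with $\emptyset\neq B\subsetneq E'$. Two of these are compatible if and only if the sets $B$ are nested. Such a split is compatible with a branch $A$ if and only if $A\subseteq B$ or $A\cap B=\emptyset$.

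For a simplex $\tau$ of $K$, possibly empty, let $\pi(\tau)$ be the partition of $E'$ into the maximal branches of $\tau$ and the remaining singletons. Adding a vertex to $\tau$ either fixes $\pi(\tau)$ or lowers its number of blocks. So the number of blocks filters the augmented cochain complex of $K$, and the associated graded complex is a direct sum over partitions.

Fix a partition $\pi$ that occurs. Suppose that it has $s$ blocks, of which $A_1,\dots,A_t$ are not singletons. The sets $A_j$ are good. A simplex with partition $\pi$ consists of the $t$ splits with branches $A_j$, together with the following independent choices.
\begin{enumerate}[(a)]
\item A chain of good sets $\{x\}\cup B$, where $B$ is a proper nonempty union of blocks.
\item For each $j$, a compatible set of good branches properly contained in $A_j$.
\end{enumerate}
So the summand for $\pi$ is the augmented cochain complex of a join $L*K_1*\dots*K_t$, shifted up by $t$.

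The sets in (a) are all judged by the first test. The function $\phi(B)=c(\{x\}\cup B)-\theta$ is submodular on unions of blocks. The singletons $\{x\}$ and $\{y\}$ are good, so $\phi(\emptyset)\geq0$ and $\phi(E')=c(\{y\})-\theta\geq0$. By Lemma~\ref{l:sphere}, $L$ is $(s-1)$-concentrated.

For (b), let $E_j$ be obtained from $E$ by identifying $E-A_j$ to one point. Define $c$ on subsets of $E_j$ by taking preimages. Push the list of tests forward to $E_j$, deleting those whose pair has become a single point. Then a subset of $E_j$ is good if and only if its preimage is. In particular all singletons are good, since $A_j$ is. The complex of good splits of $E_j$ is $K_j$, and $3\leq|E_j|\leq n-1$. By induction, $K_j$ is $(|A_j|-2)$-concentrated.

The summand for $\pi$ is therefore concentrated in degree
\[t+(s-1)+\sum_{j=1}^t(|A_j|-2)=|E'|-1=n-3.\qedhere\]
\end{proof}

\begin{remark}[Related work]
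When every split is good, $K$ is the space of trees, which Vogtmann \cite{Vogtmann} showed to be spherical. When the tests are the petals of a rose in order of increasing norm, Theorem~\ref{t:splits} is a homological form of the ascending link theorem of \cite{BSV}. Proposition~\ref{p:morse}(ii) is a cochain form of their Morse theory. What we need beyond this is the freedom to list the tests in any order.
\end{remark}

\section{The dualizing module of $\out(F_N)$}\label{s:dualizing}

\subsection{Graphs in which a flag is visible}

Let $\sigma$ be the flag
\[0=U_0\subsetneq U_1\subsetneq\dots\subsetneq U_p\subsetneq U_{p+1}=H^1(F_N;\Q).\]
Let $\cR_\sigma$ be the set of reduced marked graphs in which $\sigma$ is visible. This is a family, and $J_\sigma=H^{3N-3}(C^*(\cR_\sigma))$ by definition.

\begin{proof}[Proof of Theorem~\ref{t:open}]
We must show that $C^*(\cR_\sigma)$ is $(3N-3)$-concentrated. The \emph{level} of a nonseparating edge $e$ is the least $i$ with $\lambda_e\in U_i$. A subset of a reduced marked graph lies in $\cR_\sigma$ if and only if, for each $i$, its edges of level $i$ span $U_i/U_{i-1}$. The minimal such subsets give a basis of each quotient, so they are the bases of a direct sum of linear matroids. Thus $\cR_\sigma$ is matroidal of rank $N$, and its minimal elements are roses.

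Let $\rho$ be one of them and let $\alpha$ be a split. Then $\lambda_\alpha=\sum\pm\lambda_e$, summed over the petals $e$ whose two half-edges are separated by $\alpha$. Hence $\rho+\alpha\in\cR_\sigma$ if and only if some petal is separated. In that case the level of $\alpha$ is the greatest level of a separated petal, and $\Ex(\alpha)$ is the set of separated petals of that level.

Give each petal $e$ the test consisting of its two half-edges and the threshold $c(e)$. List these tests by decreasing level, and within a level by decreasing $c(e)$. The first petal separated by $\alpha$ is then the element of $\Ex(\alpha)$ on which $c$ is largest. As $c$ is injective, the good splits are exactly the vertices of $K^\forall_\rho$.

Singletons are good by Lemma~\ref{l:norm}(ii). So $K_\rho^\forall$ is $(2N-3)$-concentrated by Theorem~\ref{t:splits}, and Proposition~\ref{p:morse}(i) applies.
\end{proof}

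\subsection{From the spine to the building}

We pass to the building through non-spanning sets of vectors, as in the resolution of Lee and Szczarba \cite{LS}.

\begin{proposition}\label{p:compare}
For every $k$, there is an $\out(F_N)$-equivariant isomorphism
\[H^k_c(X^r_N;\Z)\cong\widetilde H_{3N-5-k}(\cT_N;J).\]
\end{proposition}

\begin{proof}
Let $P$ be a functor from the poset $\cR$ to chain complexes. Define a cochain complex by
\[\Tot(P)^n=\bigoplus_{\Gamma\in\cR}\ori(\Gamma)\otimes P(\Gamma)_{|\Gamma|-n},\]
with differential
\[\gamma\otimes z\mapsto\sum_\alpha(\alpha\wedge\gamma)\otimes z+(-1)^{|\Gamma|}\gamma\otimes\partial z.\]
In the first term, $z$ is pushed forward to $P(\Gamma+\alpha)$. The functor $\Tot$ is exact. It also preserves quasi-isomorphisms, by the finite filtration given by $|\Gamma|$.

Let $\Delta_\Gamma$ be the simplex with vertex set $\Gamma$. Let $\Delta'_\Gamma$ be the subcomplex of subsets that are not marked graphs. The relative chain complex $C_*(\Delta_\Gamma,\Delta'_\Gamma)$ is the direct sum of the groups $\ori(S)$, placed in degree $|S|-1$, over the marked graphs $S\subseteq\Gamma$. Let $\eta$ be either generator of $\ori(S)$. By \eqref{e:cube}, the map
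\[\omega_{[S,\Gamma]}\mapsto(-1)^{|\Gamma|+\binom{|S|+1}{2}}(\omega\wedge\eta)\otimes\eta\]
is an isomorphism of complexes $C_c^k(X_N^r)\to\Tot(C_*(\Delta,\Delta'))^{k+1}$. The augmented complexes $\widetilde C_*(\Delta_\Gamma)$ are acyclic, so the connecting homomorphism gives
\[H^k_c(X_N^r;\Z)\cong H^{k+2}\big(\Tot(\widetilde C_*(\Delta'))\big).\]

Let $\cT_\Gamma\subset\cT_N$ be the subcomplex of flags visible in $\Gamma$. Send a nonempty face $S$ of $\Delta'_\Gamma$ to the span of the $\lambda_e$ with $e\in S$. This subspace is proper, and it is nonzero because $\Gamma$ is reduced. We obtain a poset map to $\cT_\Gamma$. The faces sent into a given visible subspace $U$ have a greatest element, namely $\{e\in\Gamma:\lambda_e\in U\}$. So the map is a homotopy equivalence by Quillen's fiber lemma \cite{Quillen}. Composing it with barycentric subdivision gives a quasi-isomorphism $\widetilde C_*(\Delta'_\Gamma)\to\widetilde C_*(\cT_\Gamma)$ that is natural in $\Gamma$.

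It remains to compute $\Tot$ of the functor $\Gamma\mapsto\widetilde C_*(\cT_\Gamma)$. Collecting terms by flags, it is the total complex of the double complex
\[\bigoplus_{\dim\sigma=j}C^i(\cR_\sigma),\qquad\text{in total degree }i-j.\]
By Theorem~\ref{t:open}, the cohomology in the $i$-direction is $\bigoplus J_\sigma$ when $i=3N-3$ and is zero otherwise. So the total cohomology in degree $k+2$ is $\widetilde H_j(\cT_N;J)$, where $j=3N-5-k$. All of the maps used are equivariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Since $\dim\cT_N=N-2$, Proposition~\ref{p:compare} shows that $H^k_c(X_N^r;\Z)=0$ for $k<2N-3$. It also identifies $H_c^{2N-3}(X^r_N;\Z)$ with the group of top-dimensional cycles, which is free abelian by Theorem~\ref{t:open}. Since $\dim X_N^r=2N-3$, this group is the dualizing module, and $\widetilde H_j(\cT_N;J)=0$ for $j<N-2$. This gives the exact sequence.

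The group $H_c^{2N-3}(X_N^r;\Z)$ is generated by the top cubes $[S,\Gamma]$, where $\Gamma$ is trivalent and $S=\{e_1,\dots,e_N\}$ is a rose. As $\Gamma$ has no blow-ups, the connecting homomorphism sends this cube to $\pm\gamma\otimes\partial(e_1\wedge\dots\wedge e_N)$, where $\gamma$ generates $\ori(\Gamma)$. Subdividing and taking spans gives $\pm[\Gamma;e_1,\dots,e_N]$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{c:free}]
(i) We have just seen that $D$ is free abelian. Suppose that a duality group acts freely and cocompactly on a contractible homology Cohen--Macaulay complex of the same dimension. Theorem~C of \cite{WW} says that the local homology sheaf is then semistable if and only if the dualizing module is free abelian. By \cite{Vogtmann}, this applies to $X_N^r$ and a torsion-free subgroup of finite index.

(ii) The maps $J_\sigma\to J_\emptyset\to A_N$ form a morphism from $J$ to a constant coefficient system. They induce a map $D\to\St_N\otimes A_N$. This sends $[\Gamma;e_1,\dots,e_N]$ to the classical apartment of the integral basis $\lambda_{e_1},\dots,\lambda_{e_N}$, tensored with the class of $\Gamma$. Acting by $\sout(F_N)$ fixes the second factor and moves the first through all integral apartments. These generate $\St_N$ \cite{AR}, so the map is onto. Taking rational $\widetilde\Lambda$-coinvariants and applying duality on both sides gives the statement about cohomology.

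Finally, fix an orientation of $H_1(F_N;\R)$. An ordering of the edges of a trivalent marked graph then determines cyclic orders at its vertices, up to an even number of reversals. Under this correspondence our relations become the usual AS and IHX relations \cite[Section~2]{ConantV}. The $\mathfrak{so}_3$ weight system \cite{BN} respects these relations and vanishes on graphs with a separating edge. It is nonzero on a theta graph with any number of bigons inserted into an edge. So it defines a nonzero map $A_N\to\Q$.
\end{proof}

\begin{remark}\label{r:graph}
Marked graphs have finite stabilizers. So Theorem~\ref{t:open} says that $C^*(\cR_\sigma)\otimes\Q$ is a finite projective resolution of $J_\sigma\otimes\Q$ over the stabilizer of $\sigma$. In particular, $H_i(\out(F_N);J_\emptyset\otimes\Q)$ is the cohomology of the commutative graph complex of bridgeless rank $N$ graphs, at graphs with $3N-3-i$ edges.
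\end{remark}

\section{Free factor systems and their stabilizers}\label{s:ffs}

\subsection{Graphs in which a chain is visible}

A \emph{free factor system} is a set of conjugacy classes $\cA=\{[B_1],\dots,[B_k]\}$ of nontrivial subgroups, with representatives such that $B_1*\dots*B_k$ is a free factor of $F_N$. Systems are ordered by containment of factors up to conjugacy. The vertices of $\cF_N$ are the systems other than $\emptyset$ and $\{[F_N]\}$.

Let $\bA=(\cA_1<\dots<\cA_p)$ be a simplex of $\cF_N$, possibly empty. Let $\cG_\bA$ be the set of marked graphs in which every $\cA_i$ is visible. Under a forest collapse, the preimage of a subgraph is homotopy equivalent to that subgraph. So $\cG_\bA$ is a family.

For $\Gamma\in\cG_\bA$, let $\Gamma_i$ be the union of the immersed loops carried by $\cA_i$. This is the unique subgraph realizing $\cA_i$ that has no vertices of valence less than two. Put $\Gamma_0=\emptyset$ and $\Gamma_{p+1}=\Gamma$. The \emph{level} of an edge or half-edge is the least $i$ for which it lies in $\Gamma_i$. It is determined by translation lengths, so it depends only on the splitting.

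\begin{lemma}\label{l:ffsmatroid}
The family $\cG_\bA$ is matroidal of rank $r=\sum_{i=1}^{p+1}\operatorname{rank}H_1(\Gamma_i,\Gamma_{i-1})$.
\end{lemma}

\begin{proof}
The number $r$ depends only on $\bA$. Let $\widehat\Gamma$ be the disjoint union of $\Gamma_1$ and the graphs $\Gamma_i/\Gamma_{i-1}$ for $i\geq2$, where all of $\Gamma_{i-1}$ is identified to one point. Its first Betti number is $r$.

Let $e$ be an edge of level $i$ that is not a loop of $\Gamma$. Suppose that both ends of $e$ lie in $\Gamma_{i-1}$. Collapsing $e$ then lowers the Euler characteristic of the union of the edges of level less than $i$, so $\cA_{i-1}$ ceases to be visible. Otherwise, the collapse embeds $\Gamma_j$ for $j<i$, and takes $\Gamma_j$ to $\Gamma_j/e$ for $j\geq i$.

Hence $e$ can be collapsed within $\cG_\bA$ if and only if it is not a loop of $\widehat\Gamma$, and the collapse replaces $\widehat\Gamma$ by $\widehat\Gamma/e$. By induction, the minimal elements contained in $\Gamma$ are the complements of the maximal forests of $\widehat\Gamma$. These are the bases of its cographic matroid.
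\end{proof}

\begin{proposition}\label{p:ffs}
The complex $C^*(\cG_\bA)$ is $(3N-3)$-concentrated, and the complex $C^*_c(|\cG_\bA|)$ is $(3N-3-r)$-concentrated.
\end{proposition}

\begin{proof}
Let $\rho$ be minimal in $\cG_\bA$. Each edge of level $i$ in $\rho$ is a loop or has both ends in $\rho_{i-1}$. Fix a vertex $v$. To each edge $e$ at $v$ we assign a pair $P_e\subset E_v$. If $e$ is a loop, then $P_e$ consists of its two half-edges. Otherwise, $P_e$ consists of the half-edge of $e$ at $v$ and any half-edge at $v$ of lower level.

Let $\alpha$ be a split of $E_v$. Its level is the least $i$ such that both parts contain half-edges of level at most $i$. We claim that $\Ex(\alpha)$ consists of the edges $e$ at $v$ of this level for which $\alpha$ separates $P_e$.

Put $\Gamma=\rho+\alpha$. By the previous proof, we must decide which edges of $\rho$ are not loops of $\widehat\Gamma$. Edges away from $v$ and edges of level less than $i$ are unaffected by the blow-up. Edges of level greater than $i$ remain loops of $\widehat\Gamma$, as both ends of $\alpha$ lie in $\Gamma_i$. At most one end of $\alpha$ lies in $\Gamma_{i-1}$. So a loop of level $i$ ceases to be a loop of $\widehat\Gamma$ exactly when $\alpha$ separates its half-edges. Any other edge of level $i$ does so exactly when $\alpha$ separates it from the half-edges of lower level. This proves the claim.

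We now make a list of tests on $E_v$, with one block for each $i=1,\dots,p+1$ in turn. Block $i$ begins with the pairs $P_e$ for the edges $e$ of level $i$, with thresholds $c(e)$. It ends with all pairs of half-edges of level at most $i$, with a common threshold $\theta_0$. The first test that applies to a split $\alpha$ lies in the block of its level. It comes from an edge of $\Ex(\alpha)$ if there is one, and otherwise it has threshold $\theta_0$. The first test that applies to a single half-edge is the test of its own edge, so singletons are good.

We use this list in two ways.
\begin{itemize}
\item Order the pairs $P_e$ in each block by decreasing $c(e)$, and take $\theta_0=0$. The good splits are then the vertices of $K^\forall_\rho$ at $v$.
\item Order them by increasing $c(e)$, and take $\theta_0$ larger than every value of $c$ on subsets of $E_v$. The good splits are then the vertices of $K^\exists_\rho$ at $v$.
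\end{itemize}
Both complexes are joins over the vertices of $\rho$. By Theorem~\ref{t:splits} and \eqref{e:count}, both are $(3N-3-r)$-concentrated. Now apply Proposition~\ref{p:morse}.
\end{proof}

\subsection{The boundary of Outer space}

\begin{proof}[Proof of Theorem~\ref{t:boundary}]
We repeat the proof of Proposition~\ref{p:compare} with $\cG$ in place of $\cR$. Let $\cF_\Gamma$ be the poset of vertices of $\cF_N$ that are visible in $\Gamma$. Send a nonempty face $S$ of $\Delta'_\Gamma$ to the free factor system of the subgraph with edge set $\Gamma-S$. This is an order-reversing map to $\cF_\Gamma$, and it is natural in $\Gamma$.

The faces whose image is at least a given $\cA$ have a greatest element, namely the set of edges not crossed by immersed loops carried by $\cA$. So the map is a homotopy equivalence. Using Proposition~\ref{p:ffs} in place of Theorem~\ref{t:open}, we obtain
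\[H^k_c(X_N;\Z)\cong\widetilde H_{3N-5-k}(\cF_N;\widehat J).\]
The left side is $D$ for $k=2N-3$ and is zero otherwise.
\end{proof}

\subsection{Duality for stabilizers}

\begin{proof}[Proof of Theorem~\ref{t:groups}]
(i) Br\"uck and Gupta \cite[Section~5]{BG} prove that the poset of marked graphs in which each term of a given chain is realized by a core subgraph is contractible. This poset is $\cG_\bA$. The stabilizer of $\bA$ acts properly on $|\cG_\bA|$. Two elements of $\cG_\bA$ lie in the same orbit when they are isomorphic as filtered graphs, so the action is cocompact.

By Proposition~\ref{p:ffs}, the stabilizer is a virtual duality group of dimension $3N-3-r$. For a single system with $k$ factors, the exact sequence of the pair $(\Gamma,\Gamma_1)$ gives $r=N+k-1$.

(ii) It is enough to treat the pointwise stabilizer $\Mc(W)$ of a nonempty finite set $W$ of nontrivial classes. We use the following results.
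\begin{enumerate}[(a)]
\item In an extension of groups of type FP, the middle group is a duality group if and only if the kernel and the quotient are \cite{BE,Bieri}.
\item If a free group is freely indecomposable relative to $W$, then a finite-index subgroup of $\Mc(W)$ maps onto a finite-index subgroup of a product of mapping class groups of compact surfaces, with finitely generated abelian kernel \cite[Section~4]{GLsplit}.
\item These mapping class groups are virtual duality groups \cite{Harer,Ivanov}.
\item The group of outer automorphisms that act by a conjugation on each factor of a free factor system is virtually of type F \cite{GLmccool}.
\end{enumerate}
All of the groups involved are virtually torsion-free, and we apply (a) to torsion-free subgroups of finite index. By (a), (b) and (c), the result holds in the freely indecomposable case.

Otherwise, let $\cA=\{[B_1],\dots,[B_k]\}$ be the smallest free factor system carrying $W$. It is proper. Free factors are malnormal, so $W$ determines a nonempty set $W_i$ of conjugacy classes of each $B_i$. By minimality, $B_i$ is freely indecomposable relative to $W_i$. Let $P$ be the subgroup of $\out(F_N)$ that fixes each $[B_i]$. There is an exact sequence
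\[1\to K\to P\to\prod_i\out(B_i)\to1,\]
and $\Mc(W)$ is the preimage of $\prod_i\Mc(W_i)$. By (i), $P$ is a virtual duality group. By (a) and (d), so is $K$. Applying (a) to the extension $1\to K\to\Mc(W)\to\prod_i\Mc(W_i)\to1$ completes the proof.
\end{proof}

\end{document}
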